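\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\fq}{\mathbb F_q}
\newcommand{\af}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cX}{\mathcal X}
\newcommand{\bX}{\overline{\mathcal X}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\pD}{{}^{\mathrm p}\!D}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\disc}{\operatorname{disc}}

\begin{document}

\title[Square-root cancellation in Chowla's conjecture]
{Square-root cancellation in the autocorrelation of the M\"obius
function for the rational function field}
\author{Claude}
\date{Autonomous unpublished manuscript}

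\begin{abstract}
We prove that every $r$-point autocorrelation of the M\"obius function
on monic polynomials of degree $n$ over $\fq$ is at most
$7^{rn}q^{(n+1)/2}$ in absolute value when the characteristic exceeds
$n$. The exponent of $q$ cannot be lowered, and the condition on the
characteristic cannot be dropped.
\end{abstract}
\maketitle

\section{Introduction}

On square-free integers, the M\"obius function is expected to behave like
a random sequence of signs. Chowla's conjecture asks that its
autocorrelations show some cancellation. The random model suggests much
more, namely cancellation down to about the square root of the number of
terms. In this paper we prove the stronger statement for polynomials over
a finite field whose characteristic exceeds their degree.

Let $\fq$ have characteristic $p$, and let $M_n\subset\fq[x]$ be the set
of monic polynomials of degree $n$. Throughout, $n,r\ge2$, and
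$\alpha_1,\dots,\alpha_r\in\fq[x]$ are distinct polynomials of degree
less than $n$. For $\epsilon_i\in\{1,2\}$, not all even, put
\[
C(\alpha_1,\dots,\alpha_r;n)=\sum_{F\in M_n}
\mu(F+\alpha_1)^{\epsilon_1}\cdots\mu(F+\alpha_r)^{\epsilon_r}.
\]
Carmon and Rudnick \cite{CR} proved for odd $q$ that
\[
|C(\alpha_1,\dots,\alpha_r;n)|\le 2rnq^{n-1/2}+3rn^2q^{n-1},
\]
and Carmon \cite{Carmon} treated even $q$. Gorodetsky and Sawin \cite{GS}
obtained $O_n(q^{n-1})$ for the two-point correlation with a constant
shift, when $n\ge4$. For fixed odd $q>p^2r^2e^2$ and $n\to\infty$, Sawin
and Shusterman \cite{SS} proved Chowla's conjecture with a power saving
inversely proportional to $p$. Recently Gou, Wang and Xu \cite{GWX}, in
their work on prime pairs, treated two-point correlations over all large
fixed fields of odd order, by showing that cohomology vanishes in a linear
range of degrees. For a single M\"obius function in short intervals or
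square-free progressions, bounds approaching the square root are due to
Sawin \cite{Saw1,Saw2}. We show:

\begin{thm}\label{main}
Assume that $p>n$. Then for all $\alpha_i$ and $\epsilon_i$ as above,
\[
|C(\alpha_1,\dots,\alpha_r;n)|\le 7^{rn}q^{(n+1)/2}.
\]
\end{thm}

Since $q>n$, for fixed $r$ the bound is $(\#M_n)^{1/2+o(1)}$ as
$n\to\infty$, uniformly in the field and in the shifts. The next result
shows that no smaller exponent is valid for all $r$, and that $p>n$ cannot
be weakened to $p\ge n$.

\begin{thm}\label{sharp}
Fix $n\ge2$ and let $q\to\infty$ through odd prime powers. There are
$2\le r\le 2n$, distinct $\alpha_i\in\fq$ and $\epsilon_i\in\{1,2\}$, not
all even, with
\[
|C(\alpha_1,\dots,\alpha_r;n)|\ge(1-o(1))
\begin{cases}q^{(n+1)/2},&p\nmid n,\\ q^{(n+2)/2},&p\mid n.\end{cases}
\]
\end{thm}

Our upper bound needs only one M\"obius factor, and it holds in
arithmetic progressions. For a representation $\pi$ of $S_n$ and a
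square-free $F\in M_n$, let $\chi_\pi(F)$ be the trace in $\pi$ of the
Frobenius permutation of the roots of $F$. Put $\chi_\pi(F)=0$ for other
$F$.

\begin{thm}\label{general}
Let $1\le h\le n$ and $Q,R\in\fq[x]$, with $Q$ monic of degree $n-h$. Let
$d$ be the largest multiplicity of a root of $Q$, with $d=0$ if $Q=1$, and
assume that $p>h+d$. Then for irreducible representations
$\pi_2,\dots,\pi_r$ of $S_n$,
\[
\Big|\sum_{\substack{F\in M_n\\F\equiv R\bmod Q}}
\mu(F+\alpha_1)\prod_{i=2}^r\chi_{\pi_i}(F+\alpha_i)\Big|
\le B\,q^{(h+1)/2},
\]
where $B=O_{n,r}(1)$. If $p>n$, we may take $B=7^{rn}\prod_i\dim\pi_i$.
\end{thm}

As $\mu=(-1)^n\chi_\sgn$ and $\mu^2=\chi_{\mathrm{triv}}$, the case $Q=1$
contains Theorem~\ref{main}.

\begin{cor}
{\rm(i)} If $p>n$, $\alpha\ne0$ and $\deg\alpha<n$, then the sum of
$\mu(P+\alpha)$ over irreducible $P\in M_n$ has absolute value at most
$98^nq^{(n+1)/2}$.

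{\rm(ii)} If $5\le p\le n$, then
$C(\alpha_1,\dots,\alpha_r;n)=O_{n,r}(q^{n-(p-3)/2})$.
\end{cor}

For (i), the indicator function of the $n$-cycles is $1/n$ times the
alternating sum of the hook characters, whose degrees add up to $2^{n-1}$.
For (ii), sum over the classes modulo an irreducible $Q$ of degree
$n-p+2$. We do not determine the correct exponent when $p\le n$. In
particular, we obtain nothing for fixed $q$ and $n\to\infty$.

We work with the variety of ordered roots of the polynomials
$F+\alpha_i$, as in \cite{HM,Saw1}. We multiply the shifts by a parameter
$\lambda$ and compactify by stable pointed curves. The main geometric
point is that the resulting family is toroidal at infinity and at
$\lambda=0$, for all shifts. This is in the spirit of Tevelev's tropical
compactifications \cite{Tev}. It lets us pass to $\lambda$ near $0$ by a
vanishing cycles argument of Katz \cite{Hoo}, also used in \cite{Saw1,SS}.
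At $\lambda=0$ the sign character kills the locus where roots of
$F+\alpha_1$ collide, and what remains is controlled by Artin's vanishing
theorem. The constant $7^{rn}$ comes from a degeneration of exponential
sums, of the kind used by Wan and Zhang \cite{WZ}.

\section{Reduction to a vanishing problem}

\subsection{The trace formula}
Varieties are taken over $k=\overline{\mathbb F}_q$, and cohomology has
coefficients in $\Ql$, $\ell\ne p$. Let $U$ be the variety of monic
$F\equiv R\bmod Q$ of degree $n$ with all $F+\alpha_i$ square-free. It is
an affine open subset of $\af^h$. Ordering the roots of each $F+\alpha_i$
gives an \'etale cover $\widetilde U\to U$ with group $S_n^r$. Let $\cF$ be
the lisse sheaf on $U$ attached to
$\pi=\sgn\otimes\pi_2\otimes\dots\otimes\pi_r$. A superscript $\sgn$
denotes the part on which permutations of the first set of roots act by
the sign character.

By the trace formula and Deligne's theorem \cite{Del}, the sum in
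Theorem~\ref{general} has absolute value at most
\[
\sum_j q^{j/2}\dim H^j_c(U,\cF).
\]
The terms with $j<h$ vanish, since $U$ is smooth and affine. The
dimensions are $O_{n,r}(1)$ by \cite{KatzB}, since $\widetilde U$ is
defined by boundedly many equations of bounded degree. Also
$2\binom{3n}{n}\le7^n$. Hence Theorem~\ref{general} follows from two
propositions.

\begin{prop}\label{vanish}
If $p>h+d$, then $H^j_c(\widetilde U)^\sgn=0$ for $j>h+1$.
\end{prop}

\begin{prop}\label{betti}
If $p>n$, then $\dim H^j_c(U,\cF)\le\binom{3n}{n}^r\dim\pi$ for
$j=h,h+1$.
\end{prop}

\subsection{Facts about sheaves}
Write $\pD^{\ge m}$ and $\pD^{\le m}$ for the two halves of the perverse
$t$-structure. A lisse sheaf on a smooth variety of pure dimension $m$
lies in both. We use the following facts. The first four are in
\cite[\S\S2.2, 4.1, 4.4]{BBD}, and the last is the contraction lemma
\cite{Bra}.
\begin{itemize}
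\item[(P1)] If $\phi$ is quasi-finite, $R\phi_*$ preserves $\pD^{\ge m}$.
\item[(P2)] Restriction to the zero set of one function takes
$\pD^{\ge m}$ into $\pD^{\ge m-1}$.
\item[(P3)] If $\phi$ is affine, $R\phi_!$ preserves $\pD^{\ge m}$.
\item[(P4)] For a sheaf on a family over a smooth curve, whose support has
fibers of dimension at most $m$, the vanishing cycles lie in
$\pD^{\le m}$.
\item[(P5)] If an action of $\Gm$ on an affine variety $V$ extends to the
monoid $\af^1$, then $R\Gamma(V,K)=R\Gamma(V^{\Gm},K)$ for every
equivariant complex $K$.
\end{itemize}

\subsection{Bounding the Betti numbers}
Let $Y\subset(\af^n)^r$ be the set where each of the $r$ tuples
$(x_{i1},\dots,x_{in})$ has distinct entries. Let $L$ be an affine
subspace, of dimension $m$, of the space of $r$-tuples of monic
polynomials of degree $n$, and let $\widetilde L$ be its preimage in $Y$.
We claim that $H^m_c(\widetilde L)$ embeds in $\binom{3n}{n}^r$ copies of
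the regular representation of $S_n^r$.

This gives Proposition~\ref{betti} for $j=h$. For a general hyperplane
section $U'$ of $U$, the weak Lefschetz theorem
\cite[Corollary 3.4.1]{KatzA} and duality give a surjection
$H_c^{h-1}(U',\cF)(-1)\to H^{h+1}_c(U,\cF)$. So the claim also gives the
case $j=h+1$.

The variety $\widetilde L$ is cut out in $Y$ by $c=rn-m$ invariant
polynomials $L_1,\dots,L_c$ of degree at most $n$. Choose
$D\in\{2n+1,2n+2\}$ prime to $p$. On $Y\times\af^c$ consider the
Artin--Schreier sheaves of the functions
\[
\sum_l y_lL_l+\tau\Big(\sum_l y_l^2+\sum_{i,a}x_{ia}^D\Big),
\qquad\tau\in\af^1.
\]
By (P3), their groups $H_c^{rn+c}$ form a sheaf on the $\tau$-line with no
punctual sections. Its stalk at $0$, which is $H^m_c(\widetilde L)(-c)$,
therefore embeds in a general stalk. For $\tau\ne0$, completing squares
identifies the stalk with $H^{rn}_c$ on $Y$ of the Artin--Schreier sheaf
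of
\[
\tau\sum x_{ia}^D-\frac1{4\tau}\sum L_l^2 .
\]

Since $p>n$, on each intersection of diagonals, of dimension $e$ say, the
leading form of this function is diagonal with nonzero coefficients. By
\cite[3.7.2--3.7.3]{Del}, the compactly supported cohomology on that
intersection lies in degree $e$, has dimension $(D-1)^e$, and is lisse as
the lower order terms vary. By excision, the cohomology on $Y$ is also
lisse as these terms vary, and it vanishes above degree $rn$. It vanishes
below that degree by (P3). We may thus discard $\sum L_l^2$, and
inclusion--exclusion gives the dimension
\[
\big((D-1)D\cdots(D+n-2)\big)^r\le n!^r\binom{3n}{n}^r.
\]
Finally, $S_n^r$ has order prime to $p$ and acts freely on $Y$. By the
fixed point formula \cite[Theorem 3.2]{DL}, applied to the Artin--Schreier
cover, its nontrivial elements have trace zero. So the cohomology is a
multiple of the regular representation, which proves the claim.

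\subsection{Removing the common roots}
We deduce Proposition~\ref{vanish} from a statement about rational shifts.
Let $h\ge1$, and let $\gamma_1,\dots,\gamma_r\in k(x)$ be distinct, of
degree less than $h$. Here the degree is that of the numerator minus that
of the denominator. Let $A_i$ be the monic denominator of $\gamma_i$, and
suppose its roots have multiplicity at most $d$. Put
$\gamma_{ij}=\gamma_i-\gamma_j$ and $n_i=h+\deg A_i$. Let $S\subset k$ be a
finite set containing $0$, $1$, the roots of the $A_i$ and the zeros of
the $\gamma_{ij}$, $i\ne j$. Set
\[
f_i(x)=A_i(x)^{-1}\prod_{a=1}^{n_i}(x-x_{ia}).
\]
Let $X$ be the variety of tuples $(x_{ia})$ of distinct points of
$\af^1\setminus S$ such that $f_i-\gamma_i$ is a polynomial independent of
$i$.

\begin{prop}\label{key}
If $p>h+d$, then $H^j_c(X)^\sgn=0$ for $j>h+1$.
\end{prop}

To deduce Proposition~\ref{vanish}, let $S$ consist of $0$, $1$ and the
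roots of $Q\prod_{i<j}(\alpha_i-\alpha_j)$. Stratify $U$ according to
which $F+\alpha_i$ vanish at which points of $S$. On a nonempty stratum,
$F$ lies in a fixed class $R^*$ modulo $Q^*=Q\prod(x-z)$, where $z$ runs
over the points of $S$ at which some $F+\alpha_i$ vanishes and $Q$ does
not. If $\deg Q^*\ge n$, the stratum is finite.

Otherwise take $\deg R^*<\deg Q^*$, write $F=Q^*H+R^*$, and put
$\gamma_i=(R^*+\alpha_i)/Q^*$. Replacing $Q$ by $Q^*$ does not increase $h$
or $h+d$. The stratum consists of the monic $H$ for which every
$A_i(H+\gamma_i)$ is square-free and has no root in $S$. Its preimage in
$\widetilde U$ is a disjoint union of copies of $X$, and the action of the
first factor $S_n$ is induced from that of $S_{n_1}$.
Proposition~\ref{vanish} now follows from Proposition~\ref{key} by
Frobenius reciprocity and excision.

\section{Smoothness of the compactification}

In this section and the next we prove Proposition~\ref{key}. We may assume
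that $X$ is nonempty.

\subsection{The family}
Call the roots $x_{1a}$ \emph{light}. Call the other roots, the points of
$S$, and $\infty$ \emph{heavy}. Put $N=\sum n_i$. Let $M\subset\af^N$ be
the set where all these points are distinct, except that light points may
coincide with each other. Let $\cX\subset M\times\Gm$ be the closed
subvariety on which
\begin{equation}\label{family}
f_i=H+\lambda\gamma_i\qquad(1\le i\le r)
\end{equation}
for a polynomial $H$, necessarily monic of degree $h$.

Up to nilpotents, $\cX$ is finite and flat over an open set of pairs
$(H,\lambda)$. Hence it has pure dimension $h+1$, and the light points are
distinct on a dense open subset. The fiber $\cX_1$ differs from $X$ by a
locus each of whose points is fixed by a transposition of light points, so
\begin{equation}\label{collide}
H^j_c(X)^\sgn=H^j_c(\cX_1)^\sgn.
\end{equation}

\subsection{Charts}
Take Hassett's space of weighted stable curves of genus zero \cite{Has},
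with weight $1$ at heavy points and a very small weight at light points.
Let $\overline M$ be the fiber of its forgetful map to
$\overline M_{0,S\cup\{\infty\}}$ over our configuration
$S\cup\{\infty\}$. This is a smooth projective compactification of $M$
with simple normal crossings boundary.

A point of $\overline M$ is a tree of projective lines. One component $o$
separates the points of $S\cup\{\infty\}$ and is identified with the
$x$-line. Contracting the others gives morphisms
$x_{ia}:\overline M\to\PP^1$. We root the dual tree at the component
carrying $\infty$, and attach the other marked points as leaves. The word
\emph{vertex} refers to components only. Stability says that each vertex
has at least two children, not all of them light points. A vertex or leaf
is \emph{special} if it lies on a path from the root to a point of $S$,
and \emph{ordinary} otherwise.

Given such a tree, attach a variable $s_v$ to each vertex other than the
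root. Define Laurent monomials $\rho_v$ by $\rho_o=1$ and
$\rho_v=s_v\rho_{\mathrm{parent}(v)}$. Give each child $c$ a position
$\xi_c$ on its parent, and freeze some positions as follows. The child of
$o$ leading to $z\in S$ has $\xi_c=z$. Every other vertex has one child
with $\xi_c=0$: its special child if it has one, and otherwise any child
which is not a light point. This leaves $N$ free positions. Summing along
the path from the root to $x_{ia}$, put
\begin{equation}\label{chart}
x_{ia}=\sum_c\rho_{\mathrm{parent}(c)}\,\xi_c.
\end{equation}
We require siblings to have distinct positions unless both are light. Near
$s=0$, formula \eqref{chart} defines a smooth map to $\overline M$, under
which the boundary pulls back to $\prod s_v=0$. These are the usual gluing
coordinates, without a normalization of the scale on each component.

The coordinate $t$ on the component $v$ is given by $x=x_v+\rho_vt$, where
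$x_v$ is the sum \eqref{chart} along the path to $v$. Let $\varphi$ be one
of the functions $f_i$ or $\lambda\gamma_{ij}$. Its zeros and poles are
marked points. Substituting \eqref{chart} in each linear factor shows that
$\varphi$ is a Laurent monomial $\nu_v(\varphi)$ in $s,\lambda$, times a
rational function of $t$ whose value at $s=0$ has the form
\begin{equation}\label{reduction}
\bar\varphi=b\prod_{c\text{ child of }v}(t-\xi_c)^{\deg_c\varphi}.
\end{equation}
Here $\deg_c\varphi$ counts the zeros minus the poles at or below $c$, and
$b\ne0$ depends only on positions on strict ancestors of $v$. If the child
$c$ is a vertex, then
\begin{equation}\label{slope}
\nu_c(\varphi)=\nu_v(\varphi)\,s_c^{\deg_c\varphi}.
\end{equation}

Suppose a point of $M\times\Gm$ over a valued field, with $|\lambda|\le1$,
specializes to this tree. All valuations are trivial on $k$. The vertices
then correspond to the smallest closed discs containing a finite heavy
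point and another finite marked point, and the Gauss norm $|\varphi|_v$ of
the disc $v$ equals $|\nu_v(\varphi)|$. Two light points coincide in the
limit exactly when the smallest disc containing both has no heavy point.

\subsection{The compactification}
At each vertex $v$, list the monomials $\nu_v(f_i)$ and
$\nu_v(\lambda\gamma_{ij})$. If $v$ is special, add $\lambda\rho_v^{-e}$
for $1\le e\le d$. Monomials are linear functions on the cone of weights
$w$ with $w(s_v)\ge0$ and $w(\lambda)\ge0$. Subdivide this cone along the
hyperplanes where two monomials in the same list have equal weight. By
\eqref{slope}, these subdivisions agree on common faces. They therefore
define a proper toroidal modification
$\widetilde M\to\overline M\times\af^1$ \cite{KKMS}, which is
$S_{n_1}$-equivariant and is an isomorphism over $M\times\Gm$.

Let $\bX$ be the closure of $\cX$ in $\widetilde M$, and let
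$\iota:\cX\to\bX$ be the inclusion. A point $y\in\bX(k)$ lifts through
\eqref{chart} to a point $(y_0,\xi)\in U_\sigma\times\af^N$. Here
$\sigma$ is a cone of the subdivision, $U_\sigma$ is its affine toric
variety, and $y_0$ lies in the closed orbit. Let $\cX'$ be the preimage of
$\bX$ in a neighborhood of $(y_0,\xi)$. The map $\cX'\to\bX$ is smooth, and
$\cX$ pulls back to the part of $\cX'$ over the open torus of $U_\sigma$.

\begin{prop}\label{smooth}
Suppose that $\lambda(y)=0$, or that some $x_{ia}(y)=\infty$. Then
$\cX'\to U_\sigma$ is smooth at $(y_0,\xi)$.
\end{prop}

\begin{proof}
It suffices to show that the fiber over $y_0$ has tangent space of
dimension at most $h$ at $\xi$. Indeed, $N-h$ of the equations of $\cX'$
then define a scheme which is smooth over $U_\sigma$ of relative dimension
$h$. That scheme is normal, and it contains $\cX'$, which has pure
dimension $h+\dim U_\sigma$. So the two agree near our point.

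Choose an arc in $\cX'$ centered at $(y_0,\xi)$, with generic point over
$\cX$, and take absolute values along it. Its weight lies in the relative
interior of $\sigma$. So a ratio of two monomials in one list is regular
on $U_\sigma$ whenever it has absolute value at most $1$. The hypothesis on
$y$ gives
\begin{equation}\label{large}
|H|_o>|\lambda|,
\end{equation}
since $|H|_o\ge1$, with equality only if all $|x_{ia}|\le1$.

\emph{The equations at a vertex.}
Let $I_v$ be the set of $i$ for which $|f_i|_v$ is smallest. If
$i\in I_v$ and $j\notin I_v$, then $\bar f_j$ is proportional to
$\overline{\lambda\gamma_{ij}}$. Hence only the $f_i$ with $i\in I_v$ have
zeros at or below ordinary children of $v$.

For $i\in I_v$, normalize the $\bar f_i$ by dividing all the $f_i$ by the
same monomial $\nu_v(f_{i_0})$, $i_0\in I_v$. Divide the identity
$f_i-f_j=\lambda\gamma_{ij}$ by this monomial and clear denominators. The
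coefficients in $t$ are regular equations for $\cX'$. On the fiber over
$y_0$, they equate $\bar f_i-\bar f_j$, for $i,j\in I_v$, with a constant
multiple of $\overline{\lambda\gamma_{ij}}$, possibly zero. This function
does not involve the positions of the ordinary children of $v$.

Let $\theta$ run over the distinct positions of ordinary children. If
$\bar f_i$ and $\bar f_j$ both vanish at $\theta$, their difference must
be zero. So all the $\bar f_i$ which vanish at $\theta$ do so to the same
order $e_\theta$. For an ordinary vertex $c$ at $\theta$, write
$m_c=e_\theta$. Put $\kappa_v=\sum_c(m_c-1)$, summed over the ordinary
children of $v$ which are vertices.

Order the vertices so that ancestors come first. Consider the tangent
vectors to the fiber which fix all positions on vertices preceding $v$.
Let $\delta_v$ be the dimension of the space of variations $(\dot\xi_c)$
which they induce on $v$. We must prove that $\sum_v\delta_v\le h$.

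\emph{The vertex $o$ and its ancestors.}
Here every $\bar f_i$ is the reduction of $H$. This follows from
\eqref{large} at $o$, and from $\deg\gamma_i<h$ above $o$. As $r\ge2$,
each $\theta$ is then occupied by a vertex. Hence
$\delta_v+\kappa_v\le\sum_\theta e_\theta$. Let $m_z\ge0$ be the order at
$z\in S$ of the reduction of $H$ on $o$. Summing over $o$ and its
ancestors gives
\begin{equation}\label{top}
\sum(\delta_v+\kappa_v)\le h-\sum_{z\in S}m_z.
\end{equation}
Each $f_i$ has at most $h$ zeros below an ordinary child of one of these
vertices, and at most $m_z+d$ zeros in the disc $|x-z|<1$. Therefore, at
every vertex of the tree,
\begin{equation}\label{tame}
e_\theta\le h+d<p.
\end{equation}

\emph{Counting variations.}
At any other vertex, the equations show that
\[
\dot f=-\bar f_i\sum_c\frac{(\deg_c f_i)\,\dot\xi_c}{t-\xi_c}
\]
is independent of $i\in I_v$. It vanishes to order at least $e_\theta-1$
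at each $\theta$. By \eqref{tame}, it determines every $\dot\xi_c$, except
that for $e_\theta$ coincident light points it determines only the sum of
their variations. Suppose $\dot f$ is confined to the span of $m$
consecutive powers of $t$, starting at $t^0$ if $0$ is among the $\theta$,
and suppose $\sum(e_\theta-1)\le m$. The vanishing conditions are then
independent, so the space of variations has dimension at most
\begin{equation}\label{count}
m-\sum_\theta(e_\theta-1)+\sum_{\theta\text{ light}}(e_\theta-1)
=m-\kappa_v.
\end{equation}

\emph{Ordinary vertices.}
The $\bar f_i$, $i\in I_v$, are polynomials of degree $m_v<p$ which differ
by constants. Their common derivative shows that
$\sum(e_\theta-1)\le m_v-1$. Also $\deg\dot f<m_v$. The count
\eqref{count} applies even if the frozen child is allowed to move. The
simultaneous translation of all children is then an additional solution.
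Hence
\begin{equation}\label{ordinary}
\delta_v+\kappa_v\le m_v-1.
\end{equation}

\emph{Special vertices below $o$.}
Let $v$ lie on the path to $z\in S$. The $\bar f_i$ are Laurent
polynomials. Put
\[
m_v^+=\min_{i\in I_v}\deg\bar f_i,\qquad
m_v^-=\max\Big(0,\ \max_{i\in I_v}\ord_0\bar f_i\Big).
\]
We have $|\lambda\gamma_{ij}|_v=|\lambda||\rho_v|^{\ord_z\gamma_{ij}}$ and
$|\rho_v|<1$. So the differences $\bar f_i-\bar f_j$, for $i,j\in I_v$, are
constant multiples of a single power $t^l$. Thus
\[
W=t\bar f_i'-l\bar f_i
\]
is independent of $i\in I_v$. By \eqref{tame}, it has order exactly
$e_\theta-1$ at each $\theta$, and in particular $W\ne0$. We claim that $W$
involves only exponents in $[m_v^-,m_v^+]$, and $\dot f$ only exponents in
$[m_v^-,m_v^+-1]$. This is clear unless every $\bar f_i$, $i\in I_v$, has a
pole at $0$.

In that case we also use the equations which say that
$f_i-\lambda\gamma_i$ has no polar part at $t=0$. Let $e=\ord_zA_i$. These
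equations force $|f_i|_v=|\lambda\rho_v^{-e}|$, so $e$ is the same for all
$i\in I_v$ and we may take $l=-e$. On the fiber over $y_0$, they say that
the polar part of $\bar f_i$ is a fixed multiple of $t^{-e}$. Hence
neither $W$ nor $\dot f$ has a pole, and the claim holds.

Counting the nonzero roots of $W$ gives
$\sum(e_\theta-1)\le m_v^+-m_v^-$. By \eqref{count},
\begin{equation}\label{special}
\delta_v+\kappa_v\le m_v^+-m_v^-.
\end{equation}

Let $v'$ be the next vertex on the path to $z$. We show that
$I_v\cap I_{v'}\ne\emptyset$. Otherwise take $i\in I_v$ and $j\in I_{v'}$.
Then $|f_i|_v<|f_j|_v$, so $f_j$ and $\lambda\gamma_{ij}$ have equal norms
and proportional reductions at $v$. By \eqref{slope}, they have equal
norms at $v'$. This gives $|f_i|_{v'}\le|f_j|_{v'}$, so $i\in I_{v'}$, a
contradiction. Using a common index, we get $m_{v'}^+\le m_v^-$. The first
vertex below $o$ has $m^+=m_z$, and the last has $m^-\ge0$. So the right
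sides of \eqref{special} add up to at most $m_z$ along the path.

Finally, $\sum_v\kappa_v=\sum_{v\text{ ordinary}}(m_v-1)$. Adding
\eqref{top}, \eqref{ordinary} and \eqref{special} gives
$\sum_v\delta_v\le h$.
\end{proof}

\section{Vanishing of the cohomology}

\subsection{Passing to $\lambda=0$}
Let $\cX_{\bar\eta}$ be the geometric generic fiber over the
$\lambda$-line. We first compare it with $\cX_1$. Near a point of $\bX$
with $\lambda=1$ and some $x_{ia}=\infty$, Proposition~\ref{smooth}
applies, and $U_\sigma$ is the product of a toric variety with the torus
of $\lambda$. So $\iota_!\Ql$ is locally acyclic there.

Push this sheaf forward by the proper map $\bX\to(\PP^1)^N\times\af^1$. The
vanishing cycles at $\lambda=1$ are then supported on a closed subset of
$(\PP^1)^N$ contained in $\af^N$, which must be finite. By (P4), they have
no cohomology above degree $h$. Thus
\begin{equation}\label{generic}
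H^j_c(\cX_1)\cong H^j_c(\cX_{\bar\eta})\qquad(j>h+1),
\end{equation}
compatibly with $S_{n_1}$.

By Proposition~\ref{smooth} and properness, there is an affine
neighborhood $\Delta$ of $0$ in the $\lambda$-line over which $\bX$ is
normal and log smooth. In particular $\cX$ is smooth over
$\Delta\setminus\{0\}$. By \eqref{collide}, \eqref{generic} and
Poincar\'e duality, it remains to show that $H^j(\cX_{\bar\eta})^\sgn=0$
for $j<h-1$.

Let $j$ be the least degree in which this group is nonzero. For the open
part of a proper log smooth family, inertia acts tamely on cohomology
\cite{Nak}. The action of inertia at $0$ is also quasi-unipotent. So after
a twist by a Kummer sheaf $\cE$ of finite order in $\lambda$, our group has
a nonzero invariant vector. Put $\cK=R\iota_*\cE$. The Hochschild--Serre
spectral sequence and proper base change give $H^j(\bX_0,\cK)^\sgn\ne0$.

Fix $z_0\in k\setminus S$, and write $x_a$ for the morphism
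$x_{1a}:\bX\to\PP^1$. For $J\subset\{1,\dots,n_1\}$, let
$Z_J\subset\bX_0$ be the locus where $x_a=z_0$ exactly for $a\in J$. Filter
$\bX_0$ by the size of $J$ and apply Frobenius reciprocity. This reduces
Proposition~\ref{key} to the statement
\begin{equation}\label{goal}
H^j_c(Z_J,\cK)^\sgn=0\qquad(j<h-1),
\end{equation}
where $\sgn$ now refers to the permutations of $J$.

Let $V\subset\Delta\times(\PP^1)^{n_1}$ be defined by
\[
x_a\notin S\cup\{\infty\},\qquad x_b\ne z_0,\qquad x_a\ne x_b
\qquad(a\in J,\ b\notin J).
\]
It is affine. Its preimage $\bX_V$ in $\bX$ contains $Z_J$ and is proper
over $V$. The map to $V$ is quasi-finite on $\cX\cap\bX_V$, because
$\lambda$ and the light points determine $H$. By (P1), the direct image of
$\cK$ on $V$ lies in $\pD^{\ge h+1}$. If $|J|\le1$, then $Z_J$ is the
preimage of the zero set of at most two functions on $V$, and \eqref{goal}
follows from (P2) and (P3). From now on let $m=|J|\ge2$.

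\subsection{Removing the collisions}
Let $O\subset\bX_V$ be the open set where the light points indexed by $J$
are distinct \emph{on the stable curve}. Suppose two of them coincide at a
point of $Z_J$. Their transposition acts on the chart by exchanging two
equal positions, and it commutes with the map to $U_\sigma$. By
Proposition~\ref{smooth} and smooth base change, $\cK$ is pulled back from
$U_\sigma$ on this chart. So the transposition fixes the point and acts
trivially on the stalk. Stratifying by the pattern of coincidences, we get
\begin{equation}\label{clean}
H^*_c(Z_J\setminus O,\cK)^\sgn=0.
\end{equation}

For distinct $a,b\in J$, define the rational function
\[
u_{ab}=\frac{\lambda}{(x_a-x_b)f_1'(x_a)}.
\]

\begin{lem}\label{proper}
The $u_{ab}$ are regular on $O$, and the resulting map
$\phi:O\to V\times\af^{m(m-1)}$ is proper.
\end{lem}

\begin{proof}
Take a point of $\cX$ over a discretely valued field, with distinct light
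points, which specializes into $\bX_V$. By normality and the valuative
criterion, it suffices to show that it specializes into $O$ if and only if
all $|u_{ab}|\le1$.

Fix $a\in J$. Let $D$ be the smallest closed disc containing $x_a$ and
another $x_b$ with $b\in J$, and let $\rho\le1$ be its radius. All other
zeros and poles of $f_1$ are at distance at least $\rho$ from $x_a$.
Hence $|f_1|_D=\rho|f_1'(x_a)|$, and
\[
\max_b|u_{ab}|=|\lambda|/|f_1|_D.
\]
So we must show that $D$ contains a heavy point exactly when
$|f_1|_D\ge|\lambda|$. If $\rho=1$, both statements hold. If $\rho<1$, each
$\gamma_{i1}$, $i\ne1$, has a nonzero constant reduction on $D$. As
$f_1(x_a)=0$, the function $f_i=f_1+\lambda\gamma_{i1}$ then has a zero in
$D$ exactly when $|f_1|_D\ge|\lambda|$.
\end{proof}

\subsection{The locus of multiplicity $m$}
In $V\times\af^{m(m-1)}$, let $\Lambda$ be the closed set where
$\lambda=0$ and the $x_a$, $a\in J$, are all equal. Put $u=\prod u_{ab}$,
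and let $\Lambda^\circ\subset\Lambda$ be the part where $u\ne0$. Let
$E,E^\circ\subset O$ be the preimages of $\Lambda,\Lambda^\circ$. Write
$\iota^\circ$ for both open immersions. In the proof of
Lemma~\ref{proper}, if $|\lambda|<1$ and all $|u_{ab}|=1$, then $\rho<1$
and $|x_a-x_b|=\rho$ for all $b\in J\setminus\{a\}$. Therefore
\begin{equation}\label{oneeq}
E^\circ=\{y\in O:\ \lambda(y)=0,\ u(y)\ne0\}.
\end{equation}

\begin{lem}\label{extend}
The natural map $\cK|_E\to R\iota^\circ_*(\cK|_{E^\circ})$ is an
isomorphism.
\end{lem}

\begin{proof}
Take $y\in E$, with its tree and cone $\sigma$. Let $w$ be the weight of an
arc as in the proof of Proposition~\ref{smooth}. Since $y\in O$, on the
chart each $x_a-x_b$ and each $u_{ab}$ is a unit times a monomial. So $E$
and $E^\circ$ are pulled back from torus-stable subsets
$E_\sigma,E_\sigma^\circ$ of $U_\sigma$. We first show that
$E_\sigma^\circ$ is nonempty, by finding $w'\in\sigma$ with
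\begin{equation}\label{newweight}
w'(\lambda)>0,\qquad w'(x_a-x_b)>0,\qquad w'(u_{ab})=0.
\end{equation}

All the $\bar f_i$ agree on $o$. So the light points indexed by $J$ lie
below an ordinary vertex $v_0$, a child of $o$, below which each $f_i$ has
exactly $m$ zeros. At or below $v_0$ we have
$\nu_v(\lambda\gamma_{ij})=\lambda$, and there are three kinds of vertex:
\begin{itemize}
\item \emph{High}: all $|f_i|_v$ are equal and exceed $|\lambda|$. The
$\bar f_i$ agree, so every child is a vertex at which the $f_i$ again have
equal norms.
\item \emph{Level}: all $|f_i|_v$ equal $|\lambda|$. No two $\bar f_i$ have
a common zero, so all vertices below are of the third kind.
\item \emph{Low}: one $|f_i|_v$ is less than $|\lambda|$, and the others
equal $|\lambda|$. Only zeros of this $f_i$ lie below $v$, and $i\ne1$ by
stability.
\end{itemize}
The vertex $v_0$ is high or level. Put $w'(s_v)=0$ for the high and level
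vertices $v\ne v_0$, and put
\[
w'(s_{v_0})=\frac{w(\lambda)-w(\nu_o(f_1))}{m},
\]
which is positive by \eqref{large}. Leave all other coordinates of $w$
unchanged. By \eqref{slope}, every listed monomial at a high or level
vertex now has weight $w(\lambda)$. At all other vertices of the tree, the
weights of the listed monomials are unchanged. So $w'$ satisfies the
equations and weak inequalities which define $\sigma$.

The last common ancestor of two points indexed by $J$ is high or level.
Hence $w'(x_a-x_b)=w'(s_{v_0})$. Up to a unit, $(x_a-x_b)f_1'(x_a)$ is
$\nu_o(f_1)$ times a product of $m$ such differences. This proves
\eqref{newweight}.

By Proposition~\ref{smooth} and smooth base change, it remains to prove
the lemma at $y_0\in U_\sigma$, with $\cK$ the direct image of $\cE$ from
the open torus $T$. After splitting off a torus factor, we may assume that
$y_0$ is fixed by $T$. The open set $U_\tau=\{u\ne0\}$ is the affine toric
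variety of a face $\tau$ of $\sigma$. Its closed orbit lies in
$E^\circ_\sigma$, which is nonempty, closed in $U_\tau$ and $T$-stable.

Apply (P5) to cocharacters in the relative interiors of $\sigma$ and
$\tau$, chosen divisible by the order of $\cE$. We obtain
\[
\cK_{y_0}=R\Gamma(U_\sigma,\cK)=R\Gamma(T,\cE)=R\Gamma(U_\tau,\cK)
=R\Gamma(E_\sigma^\circ,\cK)
=\big(R\iota^\circ_*(\cK|_{E_\sigma^\circ})\big)_{y_0}.
\]
All these identifications are given by restriction maps, so the lemma
follows.
\end{proof}

\subsection{Conclusion of the proof}
Let $P=R\phi_*(\cK|_O)$. This is the direct image of $\cE$ under the
quasi-finite map $\phi|_{\cX\cap O}$, so $P\in\pD^{\ge h+1}$ by (P1). By
(P2), its restriction to $\{\lambda=0,\ u\ne0\}$ lies in $\pD^{\ge h}$. By
Lemma~\ref{proper} and \eqref{oneeq}, that restriction is supported on
$\Lambda^\circ$. Lemma~\ref{extend}, proper base change and (P1) now give
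\[
P|_\Lambda=R\iota^\circ_*(P|_{\Lambda^\circ})\in\pD^{\ge h}.
\]
The set $Z_J\cap O$ is the preimage of the affine subvariety of $\Lambda$
defined by the single equation $x_a=z_0$, for any $a\in J$. By (P2) and
(P3), $H^j_c(Z_J\cap O,\cK)=0$ for $j<h-1$. Together with \eqref{clean},
this proves \eqref{goal}. Proposition~\ref{key} follows, and with it
Theorems~\ref{general} and~\ref{main}.\qed

\section{Sharpness of the exponent}

We prove Theorem~\ref{sharp} by a second moment computation. As in
\cite{CR}, put $D_F(t)=\disc(F+t)$. Pellet's formula reads
\[
\mu(F+t)=(-1)^n\chi_2(D_F(t)),
\]
where $\chi_2$ is the quadratic character of $\fq$. For square-free $F$,
the polynomial $D_F$ is nonzero of degree $\deg F'\le\delta$, where
$\delta=n-1$ if $p\nmid n$ and $\delta=n-2$ if $p\mid n$.

There are $q^n-q^{n-1}$ square-free $F\in M_n$, and $(1+o(1))q^\delta$
nonzero polynomials of degree at most $\delta$ up to scalars. By
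Cauchy--Schwarz, at least $(1-o(1))q^{2n-\delta}$ square-free pairs
$(F,G)$ have $D_F$ proportional to $D_G$. For each of them,
$|\sum_t\mu(F+t)\mu(G+t)|\ge q-\delta$. Hence
\begin{align*}
\sum_{c\in\fq^{2n}}\Big(\sum_{F\in M_n}\prod_{i=1}^{2n}\mu(F+c_i)\Big)^2
&=\sum_{F,G\in M_n}\Big(\sum_{t\in\fq}\mu(F+t)\mu(G+t)\Big)^{2n}\\
&\ge(1-o(1))q^{4n-\delta}.
\end{align*}
Only $O_n(q^n)$ tuples $c$ take each value an even number of times. They
contribute $O_n(q^{3n})$, which is negligible since $\delta<n$. So for some
other tuple, the inner sum has absolute value at least
$(1-o(1))q^{n-\delta/2}$. Collecting equal entries of this tuple expresses
the inner sum as $C(\alpha_1,\dots,\alpha_r;n)$, with $2\le r\le2n$ and the
$\epsilon_i$ not all even.\qed

\end{document}
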